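# Average ranks of elliptic curves over quartic fields, via the Lagrangian Grassmannian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Order the elliptic curves $E/\mathbb Q$ by height and fix a number field $K$. Paterson proved that the average rank of $E(K)$ is bounded when $K$ is a Galois $p$-extension of a multiquadratic field and $p\le5$. We extend this to a larger class of fields, including all fields of degree at most 4 and all Galois 2-extensions of them. The key new result is that, for every cubic field $C$, the 2-Selmer group of the trace-zero surface in $\mathrm{Res}_{C/\mathbb Q}E$ has average size at most 3. We prove it by parametrizing Selmer elements by Lagrangian subspaces of an 8-dimensional symplectic space.

## 1. Introduction

For $b=(A,B)$ put $f_b(x)=x^3+Ax+B$, $\Delta(b)=4A^3+27B^2$ and $E_b:y^2=f_b(x)$. Call $b$ *minimal at* a prime $\ell$ unless $\ell^4\mid A$ and $\ell^6\mid B$. Let $\mathcal E(X)$ be the set of $E_b$ with $b\in\mathbb Z^2$ minimal at all primes, $\Delta(b)\neq0$ and $\max(4|A|^3,27B^2)\le X$.

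Write $\mathrm{Av}$ for the limsup, as $X\to\infty$, of the mean over $\mathcal E(X)$. Put $\mathrm{Avrk}(K)=\mathrm{Av}\,\mathrm{rk}\,E(K)$. Let $\Delta_K$ be the discriminant of $K$ and $\omega(n)$ the number of primes dividing $n$.

### Previous results

Bhargava and Shankar [BS1, BS2, BS3] proved that $\#\mathrm{Sel}_p(E/\mathbb Q)$ has average $p+1$ for $p=2,3,5$, and that $\mathrm{Avrk}(\mathbb Q)<0.885$. The Selmer averages are unchanged by a fixed quadratic twist [Pa, §2.3].

Paterson [Pa, Theorem 1.1] treated Galois $p$-extensions $K/F$, where $p\in\{2,3,5\}$ and $F$ is $\mathbb Q$ or multiquadratic. He proved
$$\mathrm{Avrk}(K)\le\begin{cases}[K:F]C_2(K/F)+[K:\mathbb Q]\left(C_2(F/\mathbb Q)+\frac32\right)&p=2,\ F\ne\mathbb Q,\\ [K:F]\left(C_p(K/F)+\frac{p+1}p[F:\mathbb Q]\right)&\text{otherwise.}\end{cases}$$
Here $C_p(K/F)$ is the sum of twice the number of primes of $F$ dividing $6p\Delta_K$, the degree $[F:\mathbb Q]$, a small positive term and, if $p=2$, the number of real places of $F$.

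To my knowledge this is the best previous result. It covers no field containing an $A_4$- or $S_4$-quartic field, or a cyclic field of degree 12. Indeed, none of these three groups has a normal $p$-subgroup whose quotient is an elementary abelian 2-group.

Related later work does not treat these fields either. Bhargava, Shankar and Swaminathan [BSS] proved $\mathrm{Av}\,\#\mathrm{Sel}_2(E/\mathbb Q)^2\le15$. Bhargava, Shankar and Wang [BSW] bound the average rank of all curves over $K$, among which base changes from $\mathbb Q$ have density zero. Koymans and Smith [KS] bound Selmer moments in families with constant torsion module.

### New results

Call $K$ **$p$-admissible** if every composition factor of the Galois module $\mathbb F_p[\mathrm{Hom}(K,\overline{\mathbb Q})]$

- has dimension at most 2, when $p=2$;
- is a character of order at most 2, when $p=3$ or $5$.

**Theorem 1.** *If $p\in\{2,3,5\}$ and $K$ is $p$-admissible, then*
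$$\mathrm{Avrk}(K)\le\mathrm{Av}\dim\mathrm{Sel}_p(E/K)\le[K:\mathbb Q]\,\bigl(\omega(6p\Delta_K)+3.1\bigr).$$
*Every field in Paterson's theorem is $p$-admissible. Moreover, every subfield of a Galois 2-extension of $F$ is 2-admissible if*

1. *$F$ is any number field of degree at most 4, or*
2. *$F/\mathbb Q$ is Galois with group $(\mathbb Z/3)^r$ or $(\mathbb Z/3)^r\rtimes\{\pm1\}$.*

So the average rank is bounded over every quartic field, and over every Galois field with group $A_4$, $S_4$, $\mathrm{SL}_2(\mathbb F_3)$ or $\mathrm{GL}_2(\mathbb F_3)$. It is also bounded over every abelian field of exponent dividing $3\cdot2^k$, such as $\mathbb Q(\zeta_{13})$.

The essentially new fields all arise for $p=2$. For that prime the constant also improves on Paterson's, whose bound is always at least $[K:\mathbb Q](\omega(6\Delta_K)+3.5)$.

For a cubic field $C$, define the abelian surface
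$$\mathcal A_E=\ker(\mathrm{Tr}:\mathrm{Res}_{C/\mathbb Q}E\to E).$$

**Theorem 2.** *For every cubic field $C$, we have $\mathrm{Av}\,\#\mathrm{Sel}_2(\mathcal A_E/\mathbb Q)\le3$.*

This also gives bounds that do not depend on ramification.

**Corollary 3.**

1. *Every cubic field $C$ has $\mathrm{Avrk}(C)<2.385$.*
2. *If $C$ is a cyclic cubic field, then $\mathrm{rk}\,E(C)=\mathrm{rk}\,E(\mathbb Q)$ for a set of $E$ of lower density at least $1/3$.*
3. *Let $K/\mathbb Q$ be Galois of degree $n$. If its group is $(\mathbb Z/3)^r$, then $\mathrm{Avrk}(K)<0.885+\frac23(n-1)$. If its group is $(\mathbb Z/3)^r\rtimes\{\pm1\}$, then $\mathrm{Avrk}(K)<1.935+\frac34(n-2)$.*

For example, [Pa] obtains $\mathrm{Avrk}(K)<65$ for infinitely many $S_3$-sextic fields, and notes that its method gives no uniform bound for a positive proportion of them. We obtain $\mathrm{Avrk}(K)<5$ for all of them.

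All these results are unconditional. We do not prove equality in Theorem 2, or boundedness for arbitrary $K$.

### Method and credit

Theorem 2 is a Galois twist of the second moment in [BSS]. Geometrically, it concerns three 2-coverings with sum zero. The method of [BSS] singles out one covering and describes the others by a self-adjoint operator on a quaternary quadratic space. This is not possible over $\mathbb Q$ when the Galois group permutes the three coverings transitively.

Our main observation is that these operators form one chart of the Lagrangian Grassmannian of $2\otimes2\otimes2$. That variety is symmetric in the three factors, so it can be twisted. It is also homogeneous under $\mathrm{Sp}_8$, so its points can be counted.

We follow the Bhargava–Shankar strategy in Poonen's adelic form [Po]. Orbits on quadrics were counted in [Al], and point counts on flag varieties go back to [FMT]. Section 6 adapts Paterson's dévissage.

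In §§2–5 the field $C$ is fixed, and implied constants may depend on it.

## 2. The parametrization

Let $k$ be a field of characteristic 0. The Galois group permutes the three embeddings of $C$, which we index by $1,2,3$. Write $\mathcal A_b=\mathcal A_{E_b}$. Its geometric points are the triples $(P_1,P_2,P_3)\in E_b^3$ with sum zero.

The natural isogeny $E\times\mathcal A_E\to\mathrm{Res}_{C/\mathbb Q}E$ has degree 9. Hence
$$H^1(C\otimes k,E[2])=H^1(k,E[2])\oplus H^1(k,\mathcal A_E[2]),\tag{1}$$
compatibly with the Kummer maps.

### 2.1. Binary quartics

Let $U=\langle1,t\rangle$. View binary quartics as polynomials of degree at most 4 in $t$, with $\mathrm{PGL}_2$ acting through $\mathrm{Sym}^4U\otimes\det^{-2}$. Say that a quartic has *invariants $b=(A,B)$* if its classical invariants are $I=-48A$ and $J=-1728B$. The quartic $4f_b(t)$, which has a root at $\infty$, has invariants $b$.

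For $\Delta(b)\ne0$, we use the following classical facts. See [CF, §6] and [BS1, §3.1], up to rescaling.

**(Q1)** The quartics with invariants $b$ form one $\mathrm{PGL}_2(\bar k)$-orbit. The stabilizer of $4f_b$ is $E_b[2]$, acting on the $x$-line through translations of $E_b$. So each such quartic $h$ over $k$ has a class $[h]\in H^1(k,E_b[2])$.

**(Q2)** The class $[h]$ is zero if and only if $h$ has a root in $\mathbb P^1(k)$. It lies in the Kummer image if and only if the smooth projective curve $u^2=h(t)$ has a $k$-point.

**(Q3)** The Kummer class of $P=(x,y)\in E_b(k)$ is the class of
$$h_P(t)=t^4-6xt^2+8yt-3x^2-4A.$$
This is the discriminant of the monic quadratic giving the $x$-coordinates of the other two intersections of $E_b$ with the line of slope $t$ through $P$.

### 2.2. The variety $Y$

Consider the polynomials in $t_1,t_2,t_3$ of degree at most 1 in each variable, that is, $U^{\otimes3}$. Let the Galois group act on the coefficients and permute the variables. This defines an 8-dimensional $\mathbb Q$-vector space $W$.

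The tensor cube of the alternating form $\langle1,t\rangle=1$ is a symplectic form on $W$, defined over $\mathbb Q$. Only complementary monomials pair nontrivially, and
$$\langle1,t_1t_2t_3\rangle=1,\qquad\langle t_i,t_jt_l\rangle=-1\quad(\{i,j,l\}=\{1,2,3\}).$$

Let $Y\subset\wedge^4W$ consist of the nonzero vectors $z=w_1\wedge\dots\wedge w_4$ whose span $L_z=\langle w_1,\dots,w_4\rangle$ is Lagrangian. It is homogeneous under $\mathrm{Sp}(W)$, irreducible, and of dimension 11.

The group $G=\mathrm{Res}_{C/\mathbb Q}\mathrm{PGL}_2$ acts linearly on $\wedge^4W$ and preserves $Y$. The element $(g_1,g_2,g_3)$ acts by $\wedge^4(g_1\otimes g_2\otimes g_3)\prod_i(\det g_i)^{-2}$.

Fix $\delta=\sqrt{\Delta_C}$, and let $(i,j,l)$ be a cyclic permutation of $(1,2,3)$. Expand $w_1,\dots,w_4$ in the basis $1,t_j,t_l,t_jt_l$. The coefficients form a $4\times4$ matrix of linear polynomials in $t=t_i$. Define the quartic $h_i(z)$ to be $\delta^{-1}$ times its determinant.

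Then $h_i$ is linear in $z$, and $h_i(gz)=g_ih_i(z)$. Interchanging $t_j$ and $t_l$ changes the sign of the determinant, and a Galois element inducing an odd permutation changes the sign of $\delta$. Thus $h=(h_1,h_2,h_3)$ is a $G$-equivariant map, defined over $\mathbb Q$, from $Y$ to the space of binary quartics over $C$.

### 2.3. Two explicit families

Let $s_1,s_2,s_3$ be the elementary symmetric polynomials in the $t_i$. Put
$$\kappa(b)=2\delta\,(t_2-t_1)\wedge(t_3-t_1)\wedge(s_2+A)\wedge(s_3-At_1-2B).$$

Next let $P\in\mathcal A_b(k)$, with all $P_i=(x_i,y_i)$ different from $O$. The divisor $P_1+P_2+P_3$ is cut out by a line $y=mx+c$ with $m,c\in k$. Put $\psi_i=t_jt_l-x_i$ and
$$\eta(P)=\delta\,(s_1+2m)\wedge(\psi_3-\psi_1)\wedge(\psi_2-\psi_1)\wedge\Bigl(s_3+2m\psi_1+\sum_ix_it_i-4c\Bigr).$$

**Lemma 4.** *Both $\kappa(b)$ and $\eta(P)$ lie in $Y(k)$. For each $i$,*
$$h_i(\kappa(b))=4f_b(t),\qquad h_i(\eta(P))=h_{P_i}(t+m).$$

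*Proof.* For $\kappa$, the only pairings that need checking are $\langle t_i-t_1,s_2\rangle=0$ and $\langle s_2+A,s_3-At_1-2B\rangle=-A+A=0$.

For $\eta$, let $w,w'$ be the first and last factors. Then
$$\langle w,\psi_i\rangle=-1,\quad\langle\psi_i,\psi_j\rangle=0,\quad\langle\psi_i,w'\rangle=x_i-x_i=0,\quad\langle w,w'\rangle=2m-2m=0.$$
So both spans are isotropic.

Apart from the factor $\delta$, both wedges are alternating under permutations of the indices. Hence both vectors are defined over $k$, and it suffices to compute $h_1$. The two determinants are
$$\begin{vmatrix}-t&1&0&0\\-t&0&1&0\\A&t&t&1\\-At-2B&0&0&t\end{vmatrix}=2f_b(t)$$
and
$$\begin{vmatrix}t+2m&1&1&0\\x_1-x_3&t&0&-1\\x_1-x_2&0&t&-1\\x_1t-2mx_1-4c&x_2&x_3&t+2m\end{vmatrix}=(t^2+2mt+x_2+x_3)^2-4(x_1t^2-2ct+x_2x_3).$$
Since $f_b(x)-(mx+c)^2=\prod(x-x_i)$, the last expression is the discriminant of
$$\frac{f_b(x)-(mx+c+t(x-x_1))^2}{x-x_1}=(x-x_2)(x-x_3)-2t(mx+c)-t^2(x-x_1).$$
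By (Q3) it equals $h_{P_1}(t+m)$. In particular, both wedges are nonzero. ∎

### 2.4. Orbits

**Proposition 5.** *For $z\in Y$, the three quartics $h_i(z)$ have the same invariants $\pi(z)$. If $\Delta(b)\neq0$, then $Y_b=\pi^{-1}(b)$ is a single $G(\bar k)$-orbit, and the stabilizer of $\kappa(b)$ is $\mathcal A_b[2]\subset E_b[2]^3$.*

*Proof.* Work over $\bar k$, and first define $\pi$ using $h_1$. Write $W=V\oplus t_1V$, where $V=\langle1,t_2,t_3,t_2t_3\rangle=U\otimes U$ is a quadratic space.

The leading coefficient of $h_1(z)$ is nonzero exactly when $L_z\cap V=0$. In that case
$$z=a\bigwedge_v(t_1v-Sv),\qquad h_1(z)=\delta^{-1}a\det(t-S),$$
where $v$ runs through the basis of $V$ and $S\in\mathrm{End}(V)$. The Lagrangian condition says that $S$ is self-adjoint.

The last two factors of $G$ form $\mathrm{SO}(V)/\{\pm1\}$. They fix $a$ and conjugate $S$. A self-adjoint operator with distinct eigenvalues has an orthonormal eigenbasis. So the operators with a given separable characteristic polynomial form one orbit, with stabilizer of order $2^3/2=4$.

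By (Q1), $Y_b$ is therefore one $G$-orbit, with stabilizer of order 16. It contains $\kappa(b)$, whose three quartics are equal. Hence the invariants of the $h_i$ agree on a dense open subset of $Y$, and so everywhere.

The stabilizer $H$ of $\kappa(b)$ lies in $E_b[2]^3$ and is stable under cyclic shifts. If $(P_1,P_2,P_3)\in H$, then summing its shifts gives $(P,P,P)\in H$, where $P=P_1+P_2+P_3$. Lift $P$ to $\gamma\in\mathrm{SL}_2$.

The map $\gamma^{\otimes3}$ commutes with permutations of the variables. So it preserves the sum of the nontrivial $S_3$-constituents of $L_{\kappa(b)}$, which is $\langle t_2-t_1,t_3-t_1\rangle$. But it sends $t_2-t_1$ to $(t_2-t_1)\cdot(\gamma1)(t_3)$. Thus $\gamma1$ is a constant polynomial, so $\gamma$ fixes $\infty$, and $P=O$.

Hence $H\subset\mathcal A_b[2]$, and both groups have order 16. ∎

It follows that $\pi$ is defined over $\mathbb Q$. Each $z\in Y_b(k)$ has a class $[z]\in H^1(k,\mathcal A_b[2])$, whose image under (1) is $[h(z)]$. Call $z$ *soluble* if $[z]$ lies in the Kummer image, and *nontrivial* if $[z]\ne0$.

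By (Q3), $[\eta(P)]$ is the Kummer class of $P$. By (Q2), if $z\in Y_b(\mathbb Q)$ is nontrivial, then $h_1(z)$ has nonzero leading coefficient. This last point uses that $C$ is a field.

**Corollary 6.** *The elements of $\mathrm{Sel}_2(\mathcal A_b/\mathbb Q)$ correspond bijectively to the $G(\mathbb Q)$-orbits of everywhere locally soluble points of $Y_b(\mathbb Q)$. The stabilizer of each such point has order $\#\mathcal A_b(\mathbb Q)[2]$.*

*Proof.* The rational orbits correspond to the kernel of $H^1(\mathbb Q,\mathcal A_b[2])\to H^1(\mathbb Q,G)$ [Se, I.5.4]. The target is $H^1(C,\mathrm{PGL}_2)$, which classifies quaternion algebras over $C$. By (Q3), a Selmer class gives an algebra that is split at every place, hence split. The statement on stabilizers holds because $\mathcal A_b[2]$ is commutative. ∎

### 2.5. Measures

The grading $W=W_0\oplus W_1\oplus W_2\oplus W_3$ by total degree is defined over $\mathbb Q$. Choose a basis $e_0=1\in W_0$ and $e_1,e_2,e_3\in W_1$, with dual basis $e_0^*\in W_3$ and $e_1^*,e_2^*,e_3^*\in W_2$. Put $M=\bigoplus\mathbb Ze_i$ and $\Lambda=M\oplus M^\vee$. Let $Y(\mathbb Z_p)$ be the set of points of $Y(\mathbb Q_p)$ that are primitive in $\wedge^4\Lambda\otimes\mathbb Z_p$.

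For a symmetric $4\times4$ matrix $S$, put
$$\mathrm{pl}(S)=\bigwedge_i\Bigl(e_i^*+\sum_jS_{ij}e_j\Bigr).$$
Its coordinates are, up to sign, 1 and the minors of $S$. The points $a\,\mathrm{pl}(S)$ with $a\ne0$ form the *big cell* of $Y$.

The stabilizer in $\mathrm{Sp}_8$ of a point of $Y$ is $\mathrm{SL}_4\ltimes\mathrm{Sym}_4$, which has no nontrivial characters. So $Y$ has an $\mathrm{Sp}_8$-invariant volume form $\omega_Y$, which is also $G$-invariant. Invariance under $S\mapsto S+S_0$ and $(a,S)\mapsto(u^4a,u^{-2}S)$ shows that we may take
$$\omega_Y=a^4\,da\wedge dS.$$
In particular, $\omega_Y$ is homogeneous of degree 5.

**Lemma 7.** *There is an invariant volume form $\omega_G$ on $G$ over $\mathbb Q$ such that, for every place $v$ and every measurable $\Phi\ge0$,*
$$\int_{Y(\mathbb Q_v)}\Phi\,|\omega_Y|=\int_{\mathbb Q_v^2}\frac1{\#\mathcal A_b(\mathbb Q_v)[2]}\sum_{z\in G(\mathbb Q_v)\backslash Y_b(\mathbb Q_v)}\int_{G(\mathbb Q_v)}\Phi(g^{-1}z)\,|\omega_G|\,db.$$

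*Proof.* Let $\Psi(g,b)=g\kappa(b)$. By invariance, $\Psi^*\omega_Y=j(A,B)\,\omega_G\wedge dA\wedge dB$ for a polynomial $j$. Since $\Psi$ is dominant, $j\ne0$.

The element of $G$ given by $t_i\mapsto ut_i$ sends $\kappa(u^2A,u^3B)$ to $u\kappa(A,B)$. Both $\omega_Y$ and $dA\wedge dB$ scale by $u^5$, and $\omega_G$ is bi-invariant. So $j(u^2A,u^3B)=j(A,B)$, and $j$ is constant. Rescale $\omega_G$ to make $j=1$.

Then $\pi$ is smooth over $\Delta\ne0$, and the fibre form $\omega_Y/(dA\wedge dB)$ pulls back to $\omega_G$ under every orbit map. Integrating along the fibres gives the formula. ∎

## 3. Bounded representatives

Let $\mathcal B_p\subset\mathbb Z_p^2$ be the set of minimal pairs, and let $\mathcal B_\infty\subset\mathbb R^2$ be defined by $\max(4|A|^3,27B^2)\le1$. Let $Y_v^{\rm sol}$ be the set of soluble $z\in Y(\mathbb Q_v)$ with $\pi(z)\in\mathcal B_v$ and $\Delta(\pi(z))\ne0$.

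**Lemma 8.** *For each $v$, some compact set $\Omega_v\subset Y(\mathbb Q_v)$ meets every $G(\mathbb Q_v)$-orbit in $Y_v^{\rm sol}$. For all but finitely many $p$ we may take $\Omega_p=Y(\mathbb Z_p)$.*

*Proof.* Let $b\in\mathcal B_v$ with $\Delta(b)\neq0$. Let $N_R\subset E_b(\overline{\mathbb Q}_v)$ consist of $O$ and the points with $|x|>R$. We claim that there is $R=R_v$, independent of $b$ and equal to 1 for almost all $v$, such that some $Q\in\mathcal A_b(\mathbb Q_v)$ satisfies
$$2Q_i,\ 4Q_i,\ 6Q_i\notin N_R-N_R\qquad(i=1,2,3).\tag{2}$$

Grant this, and let $P\in\mathcal A_b(\mathbb Q_v)$. For each $i$, at most one of the four points $P_i+2nQ_i$, $0\le n\le3$, lies in $N_R$. So, without changing the Kummer class of $P$, we may assume that $|x_i|\le R$ for all $i$.

Then $m^2=x_1+x_2+x_3$ and $c^2=B+x_1x_2x_3$ are bounded, and hence so is $\eta(P)$. It is also bounded away from 0, since $h_1(\eta(P))$ is monic. As $Y\cup\{0\}$ is closed, this gives $\Omega_v$.

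For almost all $p$, $\delta$ is a unit and the monomials span $\Lambda\otimes\overline{\mathbb Z}_p$. If also $R=1$, then $\eta(P)$ is integral and primitive.

*Proof of (2) for a fixed $v$.* Since $\mathcal B_v$ is bounded, the exponential map of $E_b$ is defined and injective on a disc $|u|<\epsilon_0$ independent of $b$. Moreover, for each $0<\epsilon<\epsilon_0$ there is $R$, independent of $b$, with $N_R\subset\exp\{|u|<\epsilon\}$. For finite $v$ these facts come from the formal group, whose coefficients lie in $\mathbb Z[A,B]$. For $v=\infty$ they hold because $u^2\wp(u)=1+O(u^4)$ on a fixed disc, uniformly for bounded $b$.

Choose $0\ne\theta\in C$ of trace zero whose conjugates satisfy $|n\theta_i|<\epsilon_0/2$ for $1\le n\le6$. Choose $\epsilon$ with $2\epsilon<|n\theta_i|$ for all these $n$ and $i$. Then $Q=(\exp\theta_i)_i$ satisfies (2).

*Proof of (2) for large $p$, with $R=1$.* Here $N_1$ is a group, the kernel of reduction. Let $E^\circ/\mathbb Z_p$ be the smooth locus of the Weierstrass model. The triples with sum zero form a smooth model $\mathcal A^\circ$ of $\mathcal A_b$, which is an unramified twist of $(E^\circ)^2$. We have
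$$\#\mathcal A^\circ(\mathbb F_p)\ge\#E^\circ(\mathcal O_C/p)/\#E^\circ(\mathbb F_p)\gg p^2.$$

Only $O(p)$ of these points have $12Q_i=O$ for some $i$. Indeed, there are at most 144 possible values of $Q_i$. If Frobenius moves $i$, then $Q_i$ determines $Q$. If Frobenius fixes $i$, the kernel of $Q\mapsto Q_i$ is the group of $\mathbb F_p$-points of $E^\circ$ or its quadratic twist, which has size $O(p)$.

So for large $p$ some point has $12Q_i\ne O$ for all $i$. Lift it by Hensel's lemma. ∎

## 4. Counting Lagrangian subspaces

For $S\in\mathrm{Sym}_n(\mathbb Q)$, let $\nu(S)$ be the index of $\{x\in\mathbb Z^n:Sx\in\mathbb Z^n\}$ in $\mathbb Z^n$. This is also the least common denominator of all the minors of $S$. Let $r_n(q)$ be the number of $S\in\mathrm{Sym}_n(\mathbb Q/\mathbb Z)$ with $\nu(S)=q$.

We use the classical evaluation of the Siegel series of the zero matrix (see [Ki]):
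$$\sum_q\frac{r_3(q)}{q^s}=\frac{\zeta(s-3)\zeta(2s-5)}{\zeta(s)\zeta(2s-2)},\qquad\sum_q\frac{r_4(q)}{q^s}=\frac{\zeta(s-4)\zeta(2s-5)\zeta(2s-7)}{\zeta(s)\zeta(2s-2)\zeta(2s-4)}.$$
Integration over the big cell then gives
$$\mu_p:=\mathrm{vol}\,Y(\mathbb Z_p)=(1-p^{-1})\sum_{j\ge0}r_4(p^j)p^{-5j}=(1+p^{-3})(1-p^{-8}).$$

Each of the two series is $\zeta(s-n)$ times a Dirichlet series that converges absolutely for $s>n$. Summing the corresponding convolutions gives
$$\sum_{q\le Q}r_n(q)\ll Q^{n+1}\qquad(n=3,4;\ Q>0),\tag{3}$$
and, for $q_0$ prime to $m$,
$$\sum_{q\le Q,\ q\equiv q_0\ (m)}r_4(q)\sim\frac{Q^5}{5m}\prod_{p\nmid m}\mu_p.\tag{4}$$

### 4.1. Equidistribution

**Lemma 9.** *The sets $R_q=\{S\in\mathrm{Sym}_4(\mathbb Q/\mathbb Z):\nu(S)=q\}$ equidistribute in $\mathrm{Sym}_4(\mathbb R/\mathbb Z)$ as $q\to\infty$.*

*Proof.* Let $\xi\ne0$ be an integral linear form in the ten entries of $S$. The set $R_q$ is stable under multiplication by $(\mathbb Z/q)^\times$. By Ramanujan's sum, the mean of $e^{2\pi i\xi(S)}$ over $R_q$ is bounded in absolute value by the mean of $1/\varphi(\mathrm{ord}\,\xi(S))$.

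By Weyl's criterion, it therefore suffices to fix $D$ and show that the proportion $\epsilon_q$ of $S\in R_q$ with $\mathrm{ord}\,\xi(S)\le D$ tends to 0.

The group $\mathrm{SL}_4(\mathbb Z)$ preserves $R_q$. It is Zariski dense in the connected group $\mathrm{SL}_4$, which acts irreducibly on $\mathrm{Sym}_4$. So for any $N\ge10$ we can choose inductively translates $\xi_1,\dots,\xi_N$ of $\xi$, any ten of which are linearly independent.

If ten of the $\xi_j(S)$ have order at most $D$, then the order of $S$ is bounded independently of $q$. But $q\le(\mathrm{ord}\,S)^4$. Hence $N\epsilon_q\le9$ for large $q$, and $N$ is arbitrary. ∎

**Proposition 10.** *Let $\Sigma$ be a finite set of places containing $\infty$. Let $\phi$ be a bounded, compactly supported, almost everywhere continuous function on $\prod_{v\in\Sigma}Y(\mathbb Q_v)$. Then*
$$\lim_{T\to\infty}T^{-5}\sum_z\phi\bigl(z/T,(z)_{p\in\Sigma}\bigr)=\int\phi\,|\omega_Y|\cdot\prod_{p\notin\Sigma}\mu_p,$$
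*where $z$ runs over the points of $Y(\mathbb Q)$ that lie in $Y(\mathbb Z_p)$ for all $p\notin\Sigma$.*

*Proof.* This asserts vague convergence of positive measures. So we may assume that $\phi=\phi_\infty\phi_f$, with $\phi_\infty$ continuous and $\phi_f$ locally constant.

Both sides are invariant under $\mathrm{Sp}_8(\mathbb Z)$ and under scaling by $\Sigma$-units. The group $\mathrm{Sp}_8(\mathbb Z_p)$ is transitive on $Y(\mathbb Z_p)$, and $\mathrm{Sp}_8(\mathbb Z)\to\mathrm{Sp}_8(\mathbb Z/m)$ is onto. So we may take $\phi_f$ to be the indicator of $z\equiv\mathrm{pl}(0)\pmod m$, where the primes dividing $m$ are exactly those in $\Sigma$.

The principal congruence subgroup of level $m$ is Zariski dense, so its translates of the big cell cover $Y(\mathbb R)$. By a partition of unity and approximation, we may take $\phi_\infty(a\,\mathrm{pl}(S))=\alpha(a)\beta(S)$, with $\alpha\in C_c(\mathbb R^\times)$ and $\beta\in C_c(\mathrm{Sym}_4(\mathbb R))$.

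The points being counted are now the $a\,\mathrm{pl}(mS)$ with $a\equiv1\pmod m$ an integer and $\nu(S)=|a|$. By Lemma 9, and then (4) with partial summation, the sum equals
$$\sum_{a\equiv1\ (m)}\alpha(a/T)\,r_4(|a|)\Bigl(m^{-10}\!\int\beta+o(1)\Bigr)=\frac{T^5}{m^{11}}\int\alpha(a)a^4\,da\int\beta\,\prod_{p\nmid m}\mu_p+o(T^5).$$
Since $\int\phi_f=m^{-11}$, this is the claim. ∎

### 4.2. A bound in the cusp

The *height* of a rational subspace of a Euclidean lattice is the covolume of its intersection with the lattice.

**Lemma 11.** *Let $n\in\{3,4\}$. Let $M'$ be a Euclidean lattice of rank $n$ and covolume $D$, generated by vectors of length at most 1. Give $M'\oplus M'^\vee$ the standard symplectic form and the orthogonal sum metric. Every rational Lagrangian transverse to $M'$ has height at least $1/D$. The number of them with height at most $T$ is $O(T^{n+1})$, with an absolute constant.*

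*Proof.* Such a Lagrangian is the graph of a rational symmetric map $S:M'^\vee_{\mathbb R}\to M'_{\mathbb R}$. Its height is $\nu(S)\rho(S)/D$, where $\rho(S)=\det(1+S^2)^{1/2}\ge1$ is computed in orthonormal coordinates. This proves the first claim.

The integral symmetric maps form a lattice of covolume $\asymp D^{n+1}$. It is generated by the tensors $u\otimes u$ and $u\otimes u'+u'\otimes u$, with $u,u'$ among the given generators of $M'$. So it has a fundamental domain of diameter $O(1)$.

Also $\rho(S+S')\ll\rho(S)$ for bounded $S'$, because $\rho$ is the norm of the Plücker vector and translation by $S'$ acts on that vector by a bounded linear map.

We may thus bound the count in each class modulo integral maps by a volume. Summing over the classes and using (3), the total is
$$\ll D^{-n-1}\int\sum_{q\ll TD/\rho(S)}r_n(q)\,dS\ll T^{n+1}\int\rho(S)^{-n-1}\,dS.$$
The last integral converges. In terms of the eigenvalues $\sigma_i$, the Jacobian satisfies $\prod_{i<j}|\sigma_i-\sigma_j|\le\rho(S)^{n-1}$, which leaves the integrand $\prod(1+\sigma_i^2)^{-1}$. ∎

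Give $W_{\mathbb R}$ the metric in which the $e_i,e_i^*$ are orthonormal. For $\lambda\ge1$, let $a_\lambda\in G(\mathbb R)$ be given by $1\mapsto\lambda$, $t\mapsto\lambda^{-1}t$ in each factor. It acts on $W_d$ by $\lambda^{3-2d}$.

**Proposition 12.** *The number of primitive nontrivial $z\in Y(\mathbb Q)\cap\wedge^4\Lambda$ with $\|a_\lambda^{-1}z\|\le T$ is $O(T^5\lambda^2)$, uniformly for $T>0$ and $\lambda\ge1$.*

*Proof.* Use the metric $|w|=\|a_\lambda^{-1}w\|$. Then $\|a_\lambda^{-1}z\|$ is the height of $L_z$, and $L_z$ determines $z$ up to sign. The lattice $M$ has an orthogonal basis of lengths $\lambda^{-3},\lambda^{-1},\lambda^{-1},\lambda^{-1}$.

Since $z$ is nontrivial, $h_1(z)$ has nonzero leading coefficient. So $L_z$ meets $\langle1,t_2,t_3\rangle$ trivially over $\overline{\mathbb Q}$. That space is a hyperplane in $M_{\overline{\mathbb Q}}$ containing $e_0$. Hence $L_z\cap M$ is either 0, or $\mathbb Zu$ with $u$ primitive and $u\ne\pm e_0$.

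The first case contributes $O(T^5)$, by Lemma 11.

In the second case, $L_z/\langle u\rangle$ is a Lagrangian in $u^\perp/\langle u\rangle$. The lattice in this quotient is $M'\oplus M'^\vee$, where $M'=M/\mathbb Zu$ has covolume $\lambda^{-6}/|u|$ and is generated by vectors of length at most 1. The Lagrangian is transverse to $M'$ and has height at most $T/|u|$. By Lemma 11 there are $O(T^4|u|^{-4})$ choices for it, and none unless $|u|^2\le T\lambda^{-6}$.

We have $|u|\ge\lambda^{-1}$, so this case occurs only if $T\ge\lambda^4$. For $R\ge\lambda^{-1}$ there are $O(R^4\lambda^6)$ vectors $u$ with $|u|\le R$. Each dyadic range of $|u|$ thus contributes $O(T^4\lambda^6)$. The number of ranges is $O(1+\log(T/\lambda^4))=O(T/\lambda^4)$, so the total is $O(T^5\lambda^2)$. ∎

## 5. Proof of Theorem 2

Let $\mathbf A$ be the adele ring of $\mathbb Q$, and give $G(\mathbf A)$ the Tamagawa measure defined by $\omega_G$. We use two standard facts about $\mathrm{PGL}_2$ over $C$.

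- The quotient $G(\mathbb Q)\backslash G(\mathbf A)$ has volume 2 [We].
- There is a compact $\Omega\subset G(\mathbf A)$ such that this quotient is covered by sets $\mathfrak S_\lambda\subset a_\lambda\Omega$, for $\lambda=1,2,4,\dots$, of volume $O(\lambda^{-6})$. These are the dyadic pieces of a Siegel set [Bo]. Each of the three embeddings of $C$ contributes $\lambda^{-2}$ to the modulus character.

**Test functions.** For almost all $p$, the group $G(\mathbb Z_p)$ preserves $Y(\mathbb Z_p)=\Omega_p$ and has volume $\gamma_p=1+O(p^{-2})$. For these $p$, let $\phi_p$ be the indicator of $Y(\mathbb Z_p)$. At each remaining place choose $\phi_v\ge0$ in $C_c(Y(\mathbb Q_v))$, equal to 1 on a neighbourhood of $\Omega_v$. Put
$$O_v(z)=\int_{G(\mathbb Q_v)}\phi_v(g^{-1}z)\,dg.$$

The group $G(\mathbb Q_v)$ acts properly on the locus $\Delta\neq0$. Indeed, it does so on the associated quartics, since a Möbius transformation is determined continuously by three distinct points and their images. So $O_v$ is finite and continuous on that locus. By Lemma 8 it is bounded below on $Y_v^{\rm sol}$ by a positive constant, which can be taken to be $\gamma_p$ for almost all $p$.

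Define $\Phi_v=\phi_v/O_v$ on $Y_v^{\rm sol}$, and $\Phi_v=0$ elsewhere. Then $\Phi_v$ is bounded and compactly supported, and
$$\Phi_p\le\gamma_p^{-1}\,1_{Y(\mathbb Z_p)}\quad\text{for almost all }p.\tag{5}$$
Solubility is locally constant where $\Delta\ne0$, because by (Q2) it asks for a local point on a fibre of a smooth proper family. Hence $\Phi_v$ is continuous almost everywhere.

The orbital integral of $\Phi_v$ is the indicator of $Y_v^{\rm sol}$. So Lemma 7 gives
$$\int\Phi_v\,|\omega_Y|=\int_{\mathcal B_v}\frac{\#\mathcal A_b(\mathbb Q_v)/2\mathcal A_b(\mathbb Q_v)}{\#\mathcal A_b(\mathbb Q_v)[2]}\,db=|2|_v^{-2}\,\mathrm{vol}\,\mathcal B_v.\tag{6}$$
The last step holds because $\mathcal A_b(\mathbb Q_v)$ has a finite-index subgroup isomorphic to $\mathbb Z_p^2$ or $(\mathbb R/\mathbb Z)^2$.

**Unfolding.** For $g\in G(\mathbf A)$ put
$$F_T(g)=T^{-5}\sum_{z\in Y(\mathbb Q)\ \mathrm{nontrivial}}\Phi_\infty(g_\infty^{-1}z/T)\prod_p\Phi_p(g_p^{-1}z).$$

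Fix $z$. For almost all $p$, we have $g_p^{-1}z\in Y(\mathbb Z_p)$ exactly when $g_p\in G(\mathbb Z_p)$. This is because a Möbius transformation between two integral quartics of unit discriminant is integral. Hence the integral over $G(\mathbf A)$ of the term indexed by $z$ is the product of the local integrals.

Scaling $z$ by $T$ scales $(A,B)$ to $(T^2A,T^3B)$ and preserves real solubility. So that product is 1 if $z$ is everywhere locally soluble and $E_{\pi(z)}\in\mathcal E(T^6)$, and it is 0 otherwise. By Corollary 6,
$$T^{-5}\sum_{E\in\mathcal E(T^6)}\frac{\#\mathrm{Sel}_2(\mathcal A_E)-1}{\#\mathcal A_E(\mathbb Q)[2]}=\int_{G(\mathbb Q)\backslash G(\mathbf A)}F_T(g)\,dg.\tag{7}$$

**Passing to the limit.** Suppose $g\in\mathfrak S_\lambda$ and $z$ contributes to $F_T(g)$. Then $\|a_\lambda^{-1}z\|\ll T$, and $z$ lies in a fixed compact subset of the finite adelic points of $Y$. So $z$ is a primitive vector times one of finitely many fixed rational numbers. By (5) and Proposition 12, $F_T\ll\lambda^2$ on $\mathfrak S_\lambda$. Since $\sum_\lambda\lambda^2\lambda^{-6}<\infty$, the functions $F_T$ have a common integrable majorant.

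Now fix $g$. Apply (5) outside a large finite set $\Sigma$, and then Proposition 10. This gives
$$\limsup_{T\to\infty}F_T(g)\le\prod_{v\in\Sigma}\int\Phi_v\,|\omega_Y|\cdot\prod_{p\notin\Sigma}\frac{\mu_p}{\gamma_p}.$$
By (6) and the product formula, the right side tends to $\prod_v\mathrm{vol}\,\mathcal B_v$ as $\Sigma$ grows.

By the reverse Fatou lemma, the limsup of (7) is at most $2\prod_v\mathrm{vol}\,\mathcal B_v$. Since $\#\mathcal E(T^6)\sim T^5\prod_v\mathrm{vol}\,\mathcal B_v$, we obtain
$$\mathrm{Av}\ \frac{\#\mathrm{Sel}_2(\mathcal A_E)-1}{\#\mathcal A_E(\mathbb Q)[2]}\le2.$$

**Removing the denominator.** A nonzero point of $\mathcal A_E(\mathbb Q)[2]$ is a point of $E(C)[2]$ of trace zero, so it is not defined over $\mathbb Q$. Then $f_b$ is the minimal polynomial of an integer of $C$ with trace zero and conjugates $O(T)$. There are $O(T^2)$ such curves in $\mathcal E(T^6)$.

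For these curves, $\mathcal A_E[2]$ is split by the fixed Galois closure of $C$, and Selmer classes are unramified outside $2\Delta_C\Delta(b)$. Kummer theory gives $\#\mathrm{Sel}_2(\mathcal A_E)\ll O(1)^{\omega(\Delta(b))}\ll T$. Their total contribution is $O(T^3)$, which is negligible. This proves Theorem 2. ∎

## 6. Proofs of Theorem 1 and Corollary 3

### 6.1. The listed fields are admissible

Put $P_K=\mathbb F_p[\mathrm{Hom}(K,\overline{\mathbb Q})]$. If $K'\subset K$, then $P_{K'}$ is a quotient of $P_K$. If $K/F$ is a Galois $p$-extension, then $P_K$ is filtered by copies of $P_F$, because the only simple $\mathbb F_p$-module of a $p$-group is trivial. So admissibility passes to subfields and to Galois $p$-extensions.

Multiquadratic fields are admissible for each $p$. For $p=2$ and $[F:\mathbb Q]\le4$, the constant vectors and the vectors with sum zero cut $P_F$ into pieces of dimension at most 2.

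Finally, a simple $\mathbb F_2$-module of $(\mathbb Z/3)^r$ or $(\mathbb Z/3)^r\rtimes\{\pm1\}$ is isotypic for $(\mathbb Z/3)^r$, since inversion preserves the isotypic components. It therefore factors through a subgroup of $S_3$, and has dimension at most 2.

### 6.2. Dévissage

Let $K$ be $p$-admissible. To each composition factor $N$ of $P_K$ attach an abelian variety $\mathcal A_N$ as follows.

- If $\dim N=1$, take $E$ or the corresponding quadratic twist.
- If $\dim N=2$, then $p=2$ and the Galois group permutes the three nonzero vectors of $N$ transitively. They define a cubic field, and we take its surface $\mathcal A_E$.

In each case $\dim\mathcal A_N=\dim N$ and $\mathcal A_N[p]=E[p]\otimes N$. The variety $\mathcal A_N$ has a polarization of degree prime to $p$. By Bhargava–Shankar, Theorem 2 and the inequality $pd\le p^d$,
$$\mathrm{Av}\dim\mathrm{Sel}_p(\mathcal A_N)\le\tfrac32.\tag{8}$$

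For $E=E_b$, let $\Sigma_E$ consist of $\infty$, the primes dividing $6p\Delta_K$, and the primes $\ell$ with $\ell^2\mid\Delta(b)$. For a subquotient $N$ of $P_K$, let $H(N)\subset H^1(\mathbb Q,E[p]\otimes N)$ be the subgroup of classes unramified outside $\Sigma_E$.

At $\ell\notin\Sigma_E$, the curve has reduction type $I_0$ or $I_1$, so $E(\mathbb Q_\ell^{\rm nr})$ is $p$-divisible. Over $\mathbb Q_\ell^{\rm nr}$, both $\mathrm{Res}_{K/\mathbb Q}E$ and $\mathcal A_N$ become powers of $E$. So their Kummer images are unramified. By comparing orders, they equal the full unramified subgroups. In particular, Shapiro's lemma gives $\mathrm{Sel}_p(E/K)\subset H(P_K)$.

An exact sequence $0\to N'\to N\to N''\to0$ of subquotients splits over the inertia groups outside $\Sigma_E$. Hence $H(N')\to H(N)\to H(N'')$ is exact. It follows that
$$\dim\mathrm{Sel}_p(E/K)\le\sum_N\dim H(N)\le\sum_N\Bigl(\dim\mathrm{Sel}_p(\mathcal A_N)+\sum_{v\in\Sigma_E}c_v(N)\Bigr).\tag{9}$$
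Here $N$ runs over the composition factors with multiplicity, and $c_v(N)$ is the codimension of the local Kummer image.

By Tate duality, $c_v(N)=\dim\mathcal A_N(\mathbb Q_v)/p\mathcal A_N(\mathbb Q_v)$. For a prime $\ell$, put $d_\ell=\dim\mathcal A_N(\mathbb Q_\ell)[p]\le2\dim N$. Then $c_\ell=d_\ell$ for $\ell\ne p$, and $c_p=d_p+\dim N$.

### 6.3. The local terms

**The real place.** We have $c_\infty\le\dim N$. It vanishes if $p$ is odd. It also vanishes if $p=2$ and $f_b$ has only one real root, since $E[2]$ is then a free module for complex conjugation. The curves with three real roots have density $1/5$. So $\mathrm{Av}\,c_\infty\le\frac15\dim N$.

**A fixed prime $\ell$.** We claim that $\mathrm{Av}\,d_\ell\le\dim N$. The function $d_\ell$ is bounded and locally constant where $\Delta\neq0$, so its average is its mean over $\mathcal B_\ell$. There are three cases.

- Suppose $p$ is odd. Twisting by a nonsquare unit of $\mathbb Z_\ell$ preserves the measure on $\mathcal B_\ell$. The values of $d_\ell$ at a curve and at its twist sum to at most 2. So the mean is at most 1.
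- Suppose $p=2$ and the local Galois group acts nontrivially on $N$. Then $\dim N=2$, and $N$ is self-dual and generated by one vector. So $d_\ell=\dim\mathrm{Hom}_{G_{\mathbb Q_\ell}}(N,E[2])\le2$.
- Suppose $p=2$ and the action is trivial. Then $d_\ell$ is at most $\dim N$ times the number of roots of $f_b$ in $\mathbb Z_\ell$. The substitution $B=-x^3-Ax$ shows that the mean number of roots over $\mathbb Z_\ell^2$ is $\int|3x^2+A|_\ell\,dx\,dA\le1$. The mean over $\mathcal B_\ell$ is the same, because the number of roots is invariant under $(A,B)\mapsto(\ell^4A,\ell^6B)$.

**The remaining primes.** Let $\ell\ge5$. If $\ell^2\mid\Delta(b)$, then either $\ell$ divides both $A$ and $B$, or $\ell\nmid A$ and $B$ lies in at most two classes modulo $\ell^2$ determined by $A$.

These two events have measures $\ell^{-2}$ and $(\ell-1)\ell^{-3}$ in $\mathbb Z_\ell^2$. Removing the nonminimal pairs only lowers their total density, which is thus less than $2/\ell^2$.

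They hold for $O(T^5/\ell^2+T^3/\ell+T^2)$ curves in $\mathcal E(T^6)$, and only if $\ell\ll T^3$. So the primes $\ell>Z$ contribute $O(T^5/Z+T^5/\log T)$ in total. Letting $Z\to\infty$ gives
$$\mathrm{Av}\sum_{\ell\ge5,\ \ell^2\mid\Delta(b)}d_\ell\le2\dim N\sum_{\ell\ge5}\frac2{\ell^2}<0.37\dim N.$$

Insert these bounds and (8) into (9). Since $\sum_N\dim N=[K:\mathbb Q]$, we get
$$\mathrm{Av}\dim\mathrm{Sel}_p(E/K)\le[K:\mathbb Q]\left(\tfrac32+\tfrac15+1+\omega(6p\Delta_K)+0.37\right).$$
This proves Theorem 1. ∎

### 6.4. Proof of Corollary 3

We have $\mathrm{rk}\,E(C)=\mathrm{rk}\,E(\mathbb Q)+\mathrm{rk}\,\mathcal A_E(\mathbb Q)$. By (8), the last term has average at most $3/2$. This gives part 1.

If $C$ is cyclic, then $\mathbb Z[\zeta_3]$ acts on $\mathcal A_E$. So $\mathrm{Sel}_2(\mathcal A_E)$ is an $\mathbb F_4$-vector space, of dimension $d$ say. Since $4^d\ge1+3d$, Theorem 2 gives $\mathrm{Av}\,d\le2/3$. Thus $d=0$ on a set of lower density at least $1/3$, which is part 2. It also follows that $\mathrm{Av}\,\mathrm{rk}\,\mathcal A_E(\mathbb Q)\le4/3$.

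For part 3, decompose $E(K)\otimes\mathbb Q$ into isotypic components. The trivial component contributes less than $0.885$ on average.

For $(\mathbb Z/3)^r$, the other components correspond to the $(n-1)/2$ cyclic cubic subfields. Each contributes at most $4/3$.

For $(\mathbb Z/3)^r\rtimes\{\pm1\}$, there is one quadratic character. It contributes at most $1.05$, by the 5-Selmer average and the inequality $20d-15\le5^d$, as in [BS3]. There are also $(n-2)/4$ two-dimensional representations. Each occurs with multiplicity $\mathrm{rk}\,\mathcal A_E(\mathbb Q)$ for a cubic subfield, and so contributes at most 3. Summing gives the stated bounds. ∎
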